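\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bH}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dom}{\vartriangleleft}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\title[Gibbs measures and the critical temperature]{Nonlinear Gibbs measures and the critical temperature of lattice Bose gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

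\begin{abstract}
We prove that, in the mean-field/large temperature regime, the reduced density matrices of the Bose--Hubbard model lie entrywise between those of two nonlinear Gibbs measures with arbitrarily close coupling constants. The bounds have no prefactor and no additive error. They hold in every volume and at all distances, on both sides of the phase transition. It follows that the classical field theory gives the exact asymptotics of the Bose--Einstein condensation temperature in dimensions $d\ge3$, and of the Berezinskii--Kosterlitz--Thouless temperature in dimension two. The proof rests on versions of Ginibre's inequality which withstand the quantum corrections.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Gibbs measure of the defocusing nonlinear Schr\"odinger (NLS) functional,
\begin{equation}\label{eq:intro mu}
d\mu_g(u)=\frac1{z_g}\exp\Big(-\av{u,hu}-\frac g2\int|u|^4\Big)\,du,
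\end{equation}
is the classical counterpart of a Bose gas with one-body Hamiltonian $h$, large temperature $T$ and small coupling constant $\lambda=g/T$. Lewin, Nam and Rougerie derived it from the grand-canonical ensemble for trapped one-dimensional gases~\cite{LNR15,LNR18}. Renormalized measures in two and three dimensions were obtained later, first for nonlocal interactions~\cite{LNR21,FKSS22} and then for local ones~\cite{FKSS25,NZZ,Liang}.

Much of the physical interest of this limit comes from the belief that~\eqref{eq:intro mu} governs the \emph{phase transition} of the gas~\cite{Baym}. The accepted values of the transition temperatures of weakly interacting bosons are in fact obtained by simulating~\eqref{eq:intro mu} on a lattice~\cite{AM,KPS,PRS}. The derivations just quoted deal with confined systems, which have no sharp transition. On $\Z^d$, Fr\"ohlich, Knowles, Schlein and Sohinger~\cite{FKSS23} took the thermodynamic limit when the chemical potential is negative and $g$ is small, that is, deep in the normal phase. Three obstacles stand between these results and the critical temperature.
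\begin{itemize}
\item[\textbf{(a)}] The phase is decided by correlations at infinite distance. Convergence of free energies or of local observables does not control them.
\item[\textbf{(b)}] The classical model has no small parameter near its critical point, and its correlations decay slowly in the whole low temperature phase.
\item[\textbf{(c)}] The classical model is usually studied by reflection positivity and correlation inequalities. Neither is available for bosons with a finite repulsion.
\end{itemize}

In this paper we overcome these obstacles for lattice bosons with on-site repulsion. Our starting point is the key estimate of~\cite[Proposition~4.1]{LNR18}, namely the pointwise bound $0\le\Gamma^{(k)}_{\lambda,T}\le C\,\Gamma^{(k)}_{0,T}$ on the kernels of the reduced density matrices. There the reference system is the free gas, and $C$ is a ratio of partition functions, which would grow exponentially with the volume. We take the \emph{interacting} classical measure as the reference, and prove the pointwise bounds
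\begin{equation}\label{eq:intro main}
\gamma^{(k)}_{(1+\eps)g}\ \le\ \frac{k!}{T^k}\,\Gamma^{(k)}_{\lambda,T}\ \le\ \gamma^{(k)}_{(1-\eps)g},
\end{equation}
where $\gamma_g^{(k)}$ are the density matrices of $\mu_g$. The number $\eps>0$ is arbitrary, and the required smallness of $\lambda$ does not depend on the volume. Since $g=\lambda T$, this says that quantum effects change the correlations less than a small relative change of temperature does. In particular the critical temperature satisfies
$$T_c(\lambda)=\frac{g_c+o(1)}{\lambda},$$
where $g_c$ is the true critical point of the classical theory.

Let us compare with what is known on the quantum side. Hard-core lattice bosons at half filling condense, by reflection positivity~\cite{DLS}. A recent preprint~\cite{OAI} obtains condensation for dilute hard spheres in the continuum at some positive temperature. Upper bounds on the critical temperature of the dilute gas are given in~\cite{SU,NNSS}. For quantum spins, the Berezin--Lieb inequalities~\cite{Berezin,Lieb} place the free energy between two classical ones, and~\eqref{eq:intro main} can be seen as an analogue for correlations. Biskup, Chayes and Starr~\cite{BCS} transferred phase transitions proved by chessboard estimates to reflection positive models with large spin. None of these works identifies the critical point with that of a classical field theory.

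The two halves of~\eqref{eq:intro main} have different proofs. Both use the inequalities of Ginibre~\cite{Ginibre} and Wells~\cite{Wells,BLP}. For the lower bound, we write the Bose gas as a classical model with rare defects whose weights are nonnegative, and we erase the defects. The resulting dilution is handled by an argument of Dario and Garban~\cite{DG}; see also~\cite{Pei} on weak dilution of the XY model. For the upper bound, we view Ginibre's duplicated integrand as a positive operator. We show that the quantum corrections are small \emph{relative to this operator}, which is possible however large the correlation length is.

\section{Main result}

Let $\Lambda$ be a finite set and $h$ a real symmetric matrix on $\ell^2(\Lambda)$ such that
\begin{equation}\label{eq:h}
h(x,y)\le0\ \text{ for }x\ne y,\qquad |h(x,y)|\le M,\qquad \#\{y\neq x: h(x,y)\ne0\}\le D .
\end{equation}
The chemical potential is included in $h$, which need not be a positive operator. The main example is $h=-\Delta-\kappa$ on a discrete box or torus. One may add any bounded external potential. On the bosonic Fock space over $\ell^2(\Lambda)$ we consider the Bose--Hubbard Hamiltonian and its Gibbs state,
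$$
\bH_\lambda=\sum_{x,y}h(x,y)a_x^*a_y+\frac\lambda2\sum_xa_x^*a_x^*a_xa_x,\qquad
\Gamma_{\lambda,T}=\frac{e^{-\bH_\lambda/T}}{\Tr e^{-\bH_\lambda/T}} .
$$
For $X,Y\in\Lambda^k$, the reduced density matrices have the kernels
$$
\Gamma^{(k)}_{\lambda,T}(X;Y)=\frac1{k!}\Tr\big[a^*_{y_1}\cdots a^*_{y_k}a_{x_1}\cdots a_{x_k}\Gamma_{\lambda,T}\big].
$$
The classical objects are the probability measure~\eqref{eq:intro mu} on $\mathbb C^\Lambda$, with $\int|u|^4=\sum_x|u_x|^4$, and
$$
\gamma_g^{(k)}(X;Y)=\int u_{x_1}\cdots u_{x_k}\,\overline{u_{y_1}\cdots u_{y_k}}\,d\mu_g(u).
$$

\begin{theorem}[\textbf{Two-sided comparison with nonlinear Gibbs measures}]\label{thm:main}\mbox{}\\
Let $D,k\ge1$, $M,g_0>0$ and $0<\eps<1$. There is $\lambda_0>0$, depending only on these five numbers, with the following property. Let $(\Lambda,h)$ satisfy~\eqref{eq:h}, let $0<\lambda\le\lambda_0$ and let $g:=\lambda T\ge g_0$. Then
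\begin{equation}\label{eq:main}
\gamma^{(k)}_{(1+\eps)g}(X;Y)\ \le\ \frac{k!}{T^k}\,\Gamma^{(k)}_{\lambda,T}(X;Y)\ \le\ \gamma^{(k)}_{(1-\eps)g}(X;Y)
\end{equation}
for all $X,Y\in\Lambda^k$.
\end{theorem}

To discuss phase transitions, fix $\kappa>0$ and take $h=-\Delta-\kappa$ on $(\Z/L\Z)^d$, with $L$ even. For a sequence $G=(G_L)$ of one-body density matrices, define the condensate density and the inverse correlation length by
$$
\varrho[G]=\liminf_{L\to\infty}\frac1{L^d}\sum_xG_L(0;x),\qquad
\gm[G]=\liminf_{|x|\to\infty}\frac{-1}{|x|}\log\Big(\limsup_{L\to\infty}G_L(0;x)\Big).
$$
The quantum and classical thresholds are
\begin{align*}
T_{\rm BEC}(\lambda)&=\sup\{T:\varrho[\Gamma^{(1)}_{\lambda,T}]>0\},& g_{\rm BEC}&=\sup\{g:\varrho[\gamma^{(1)}_g]>0\},\\
T_{\infty}(\lambda)&=\sup\{T:\gm[\Gamma^{(1)}_{\lambda,T}]=0\},& g_{\infty}&=\sup\{g:\gm[\gamma^{(1)}_g]=0\}.
\end{align*}
For $d=2$, the temperature $T_\infty$ at which the correlation length becomes infinite is the Berezinskii--Kosterlitz--Thouless temperature.

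\begin{corollary}[\textbf{Critical temperatures}]\label{cor:Tc}\mbox{}\\
For every $\kappa>0$,
$$
\lim_{\lambda\to0}\lambda T_{\rm BEC}(\lambda)=g_{\rm BEC}\in(0,\infty)\quad(d\ge3),\qquad
\lim_{\lambda\to0}\lambda T_{\infty}(\lambda)=g_{\infty}\in(0,\infty)\quad(d\ge2).
$$
Given $g_0,\eps>0$ and for $\lambda$ small, there is condensation on the whole range $g_0\le\lambda T\le(1-\eps)g_{\rm BEC}$, and the correlation length is infinite for $g_0\le\lambda T\le(1-\eps)g_\infty$. Moreover, for all but countably many $g>0$,
$$
\lim_{T\to\infty}T^{-1}\varrho\big[\Gamma^{(1)}_{g/T,T}\big]=\varrho\big[\gamma^{(1)}_g\big],\qquad
\lim_{T\to\infty}\gm\big[\Gamma^{(1)}_{g/T,T}\big]=\gm\big[\gamma^{(1)}_g\big].
$$
\end{corollary}

\begin{remark}[Scope]\mbox{}\\
The thermodynamic limit is taken before the mean-field limit. One expects $g_{\rm BEC}=g_\infty$ for $d\ge3$, but we do not need this: each quantum threshold converges to its own classical counterpart. Since~\eqref{eq:main} is pointwise, other boundary conditions and other definitions of long-range order can be treated in the same way.

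Our results concern the lattice gas at fixed chemical potential, whose critical density is of order $1/\lambda$. They do not give the conjectured shift of the critical temperature of the dilute continuum gas~\cite{Baym}. That would require removing the lattice cut-off at the same time.\hfill$\diamond$
\end{remark}

\noindent\textbf{Normalization.} It suffices to prove Theorem~\ref{thm:main} for $M=1$, $g$ fixed and $T\to\infty$. Indeed, put $g_*=g_0/M^2$ and $t=(g_*/g)^{1/2}\le1/M$. Replacing $(h,\lambda,T)$ by $(th,t\lambda,tT)$ does not change the Gibbs state, turns $g$ into $g_*$, and multiplies the three members of~\eqref{eq:main} by $t^{-k}$. The new temperature is at least $\sqrt{g_0g_*}/\lambda$.

We regard $\Lambda$ as a graph whose edges $e=xy$ are the pairs of distinct sites with $J_e:=-h(x,y)>0$. Thus $J_e\le1$ and $v_x:=h(x,x)\in[-1,1]$. All estimates on a single site will be uniform in $v=v_x\in[-1,1]$, and we omit $x$ from the notation for one-site objects. No constant depends on $\Lambda$ or $h$. We will attach two more neighbours to each site in Section~\ref{sec:upper}, so we replace $D$ by $D+2$ from now on.

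\section{Gibbs measures based on discrete NLS functionals}

\subsection{The inequalities of Ginibre and Wells}
Write $u_x=r_xe^{i\theta_x}$ and $V_e(u)=2J_e\operatorname{Re}(\bar u_xu_y)$. Let $\sigma=(\sigma_x)$ be probability measures on $[0,\infty)$ for which $e^{Cr^2}$ is integrable for every $C$. We denote by $\av\cdot_\sigma$ the expectation for the probability measure proportional to
$$\prod_ee^{V_e(u)}\prod_xd\sigma_x(r_x)\,d\theta_x .$$
Angles are always integrated with the normalized Haar measure. The measure $\mu_g$ corresponds to the probability measures
$$d\sigma_g(r)\propto e^{-vr^2-gr^4/2}\,r\,dr,\qquad\text{with moments}\quad m_g(\ell)=\int r^\ell d\sigma_g(r).$$
An integration by parts gives
\begin{equation}\label{eq:ibp}
\big\langle\big((hu)_x+g|u_x|^2u_x\big)\bar u_y\big\rangle_{\sigma_g}=\delta_{xy}.
\end{equation}
Taking for $x=y$ a site where $s=\av{|u_x|^2}_{\sigma_g}$ is maximal, we find $gs^2\le1+(1+D)s$. Hence
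\begin{equation}\label{eq:apriori}
\max_x\av{|u_x|^2}_{\sigma_g}\le C(g,D).
\end{equation}

Following Ginibre, we parametrize two copies of the field by
$$u_x=r_xe^{i(\phi_x-\psi_x)},\qquad u'_x=r'_xe^{i(\phi_x+\psi_x)}.$$
If $\phi,\psi$ are independent and uniform, then so are the phases of $u$ and $u'$. A continuous function $P(\phi,\psi)$ is a \emph{positive kernel}, written $P\succeq0$, if it defines a positive semi-definite operator. Positive kernels have nonnegative integrals. By Schur's theorem they are stable under pointwise products.

Let $\cC$ be the set of series
$$\sum_{(i_x),(j_x)}P_{ij}(\phi,\psi)\prod_x(r_x+r_x')^{i_x}(r_x-r'_x)^{j_x},\qquad P_{ij}\succeq0,$$
for which the sum of the absolute values is at most $C\exp(C\sum_x(r_x^2+r_x'^2))$ for some $C$. This set is stable under sums and products. If $O(u)=r^\alpha\cos(n\cdot\theta)$ is the real part of a monomial in $u,\bar u$, then
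$$O(u)\pm O(u')=(r^\alpha\pm r'^\alpha)\cos(n\cdot\phi)\cos(n\cdot\psi)+(r^\alpha\mp r'^\alpha)\sin(n\cdot\phi)\sin(n\cdot\psi).$$
The polynomials $r^\alpha\pm r'^\alpha$ have nonnegative coefficients in the variables $r_x+r'_x$ and $r_x-r_x'$. Therefore
\begin{equation}\label{eq:cone}
O(u)\pm O(u')\in\cC,\qquad e^{V_e(u)+V_e(u')}\in\cC .
\end{equation}
For a measure $\pi$ on $[0,\infty)^2$ put
$$[\pi]_{ij}=\int(r+r')^i(r-r')^jd\pi,\qquad[\pi]^+_{ij}=\int(r+r')^i|r-r'|^jd\pi .$$
We call $\pi$ \emph{Wells-positive} if $[\pi]_{ij}\ge0$ for all integers $i,j\ge0$. Examples are $\sigma\otimes\sigma$ and $\sigma\otimes\delta_0$.

\begin{lemma}[\textbf{Ginibre and Wells inequalities} \cite{Ginibre,Wells,BLP}]\label{lem:GW}\mbox{}\\
Let $O,\widetilde O$ be real parts of monomials. If $\sigma_x\otimes\sigma'_x$ is Wells-positive for every $x$, then $\av O_\sigma\ge\av O_{\sigma'}$. Moreover $\av{O\widetilde O}_\sigma\ge\av O_\sigma\av{\widetilde O}_\sigma$ and $\av O_\sigma\ge0$.
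\end{lemma}

\begin{proof}
Up to a positive factor, $\av O_\sigma-\av O_{\sigma'}$ is the integral of
$$(O(u)-O(u'))\prod_ee^{V_e(u)+V_e(u')}\in\cC,$$
which is nonnegative term by term. For the second statement, take $\sigma'=\sigma$ and insert the factor $\widetilde O(u)-\widetilde O(u')$. For the third, take $\sigma'=\delta_0$.
\end{proof}

\subsection{Changing the coupling constant}
Decreasing $g$ leaves some room in Wells' condition, which we now quantify. For $1\le R\le\infty$, let $\sigma_g^R$ be $\sigma_g$ conditioned on $[0,R]$.

\begin{lemma}[\textbf{One-site measures}]\label{lem:site}\mbox{}\\
Let $g>0$ and $0<g'<g''$.
\begin{itemize}
\item[(i)] Put $\zeta_\ell=1+(\ell/2g)^{1/4}$. As $\ell\to\infty$, both $m_g(\ell)$ and $\zeta_\ell^\ell\,\sigma_g([\zeta_\ell,\infty))$ are of the form $\big(\ell/(2eg)\big)^{\ell/4}e^{o(\ell)}$. Also $m_{g''}(\ell)<m_{g'}(\ell)$ for $\ell\ge1$.
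\item[(ii)] The measure $\pi=\sigma_{g'}\otimes\sigma_{g''}^R$ satisfies $[\pi]_{ij}\ge c[\pi]^+_{ij}$, with $c>0$ independent of $i,j$ and $R$.
\item[(iii)] There is $0<q<1$ such that $((1-q)\sigma_{g'}+q\delta_0)\otimes\sigma_{g''}$ is Wells-positive.
\end{itemize}
\end{lemma}

\begin{proof}
The asymptotics in (i) follow from Laplace's method. The strict inequality holds because $d\sigma_{g'}/d\sigma_{g''}$ is strictly increasing.

In (ii) we may assume that $j$ is odd. For $r>r'$, the density of $\pi$ at $(r',r)$ is at most $e^{-(g''-g')(r^4-r'^4)/2}$ times its density at $(r,r')$. With $F=(r+r')^i(r-r')^j$, this gives
$$[\pi]_{ij}\ge c\int_{r^4\ge r'^4+1}F\,d\pi,\qquad[\pi]^+_{ij}\le2\int_{r\ge r'}F\,d\pi .$$
Under $\sigma_{g'}$ the variable $y=r^4$ has a density proportional to $y^{-1/2}e^{-v\sqrt y-g'y/2}$. Hence $\sigma_{g'}(r^4\ge y+1)\ge c\,\sigma_{g'}(r^4\ge y)$ for all $y\ge0$. Since $F$ increases with $r\ge r'$, the two integrals above are comparable.

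For (iii), let $\ell=i+j$ and define $\zeta_\ell$ with $g'$ in place of $g$. By (ii) and (i),
$$[\sigma_{g'}\otimes\sigma_{g''}]_{ij}\ge c\,\sigma_{g''}([0,1])\,(\zeta_\ell-1)^\ell\sigma_{g'}([\zeta_\ell,\infty))\ge c'\,m_{g''}(\ell).$$
On the other hand $[\delta_0\otimes\sigma_{g''}]_{ij}\ge-m_{g''}(\ell)$.
\end{proof}

By (ii) and Lemma~\ref{lem:GW}, $\gamma_g^{(k)}(X;Y)$ is nonincreasing in $g$.

\subsection{Domination of non-ferromagnetic terms}
The quantum corrections will not belong to $\cC$. To estimate them, we write
$$K\dom P\qquad\text{if}\qquad\begin{pmatrix}P&K\\K^*&P\end{pmatrix}\succeq0,\qquad\text{where }K^*(\phi,\psi)=\overline{K(\psi,\phi)}.$$
The matrix is regarded as a kernel on two disjoint copies of the torus. Such relations can be added, integrated and, by Schur's theorem, multiplied. They persist if $P$ is increased in the sense of $\preceq$, or if $K$ is multiplied by a number of modulus at most one. If $K=K^*$, then $K\dom P$ implies $-P\preceq K\preceq P$.

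\begin{lemma}[\textbf{Kernel estimate for one edge}]\label{lem:edge}\mbox{}\\
For two angles $\phi,\psi$, let $F_t(\phi,\psi)=e^{2t\cos(\phi-\psi)}$.
\begin{itemize}
\item[(i)] If $t,t_0\in[0,t_1]$ and $n,n'\ge0$ are integers, then
$$\frac{t_0^{n+n'}}{n!\,n'!}\,e^{i(n-n')(\phi+\psi)}F_t\ \dom\ e^{2t_0}F_{t_1}.$$
\item[(ii)] If $0\le t'\le\min(t,1)/40$, then $0\preceq F_t\preceq2F_t\,e^{2t'\cos(\phi+\psi)}$.
\end{itemize}
\end{lemma}

\begin{proof}
The Fourier coefficients of $e^{2t\cos\theta}$ are $f_t(l)=\sum_{n-n'=l}t^{n+n'}/(n!\,n'!)$. They are nonnegative and increase with $t$. Writing $|l\rangle$ for the function $e^{il\phi}$, we have
\begin{equation}\label{eq:shift}
e^{ij(\phi+\psi)}F_t=\sum_{l\in\Z}f_t(l)\,|l+j\rangle\langle l-j| .
\end{equation}
The kernel $F_te^{2t\cos(\phi+\psi)}=e^{4t\cos\phi\cos\psi}$ is positive, and by~\eqref{eq:shift} its matrix element with indices $(l+j,l-j)$ is $f_t(l)f_t(j)$. The Cauchy--Schwarz inequality gives
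$$f_t(l)f_t(j)\le f_t(0)\sqrt{f_t(l+j)f_t(l-j)} .$$
The ratio $f_t(j)/f_t(0)$ is nondecreasing in $t$. Indeed its derivative is the covariance of $\cos j\theta$ and $2\cos\theta$, which is nonnegative by Lemma~\ref{lem:GW}. For $j=n-n'$ we deduce
$$e^{-2t_0}\frac{t_0^{n+n'}}{n!\,n'!}f_t(l)\le\frac{f_{t_0}(j)}{f_{t_0}(0)}f_t(l)\le\frac{f_{t_1}(j)}{f_{t_1}(0)}f_{t_1}(l)\le\sqrt{f_{t_1}(l+j)f_{t_1}(l-j)} .$$
By~\eqref{eq:shift}, the block operator in (i) is therefore a direct sum over $l$ of positive $2\times2$ matrices.

For (ii), expand $e^{2t'\cos(\phi+\psi)}-1$ and apply (i) with $t_1=t$ and $t_0=\min(t,1)$. We obtain
$$F_t\big(e^{2t'\cos(\phi+\psi)}-1\big)\dom e^2\big((40/39)^2-1\big)F_t\preceq\tfrac12F_t .$$
The left side is self-adjoint, and the claim follows.
\end{proof}

\section{One-site estimates and polymer expansion}

\subsection{Expansion in the hopping}
Put $\nu=1/T\le1$ and $b_x=\sqrt\nu\,a_x$. Then
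$$\frac{\bH_\lambda}T=\sum_x\cW_x-\sum_{e=xy}J_e(b_x^*b_y+b_y^*b_x),\qquad\cW=W(b^*b),\qquad W(s)=vs+\frac g2s(s-\nu).$$
A \emph{word} $\omega$ of length $\ell$ is a sequence of letters $b^{\sharp}_1,\dots,b^\sharp_\ell\in\{b,b^*\}$, placed at times $0\le\tau_1\le\dots\le\tau_\ell\le1$. Its weight is
$$w(\omega)=\frac{\Tr\big[e^{-(1-\tau_\ell)\cW}b^\sharp_\ell\cdots e^{-(\tau_2-\tau_1)\cW}b_1^\sharp e^{-\tau_1\cW}\big]}{\Tr e^{-\cW}}\ge0 .$$
The weight vanishes unless $\omega$ is \emph{neutral}, meaning that $b$ and $b^*$ occur equally often. It is invariant under the \emph{reversal} $\tau\mapsto1-\tau$, $b\leftrightarrow b^*$. A letter $b^*$ at time $0$ or $b$ at time $1$ is called a \emph{boundary letter}. The other letters are called interior.

A \emph{current} $N$ assigns integers $N_{xy},N_{yx}\ge0$ to each edge $xy$. Each of the $N_{xy}$ jumps receives an independent uniform time in $[0,1]$, and places a letter $b^*$ at $x$ and a letter $b$ at $y$ at that time. This defines a random word $\omega_x$, of length $\ell_x$, at every site. Dyson's expansion reads
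\begin{equation}\label{eq:dyson}
Z:=\frac{\Tr e^{-\bH_\lambda/T}}{\prod_x\Tr e^{-\cW_x}}=\sum_N\frac{J^N}{N!}\,\E\prod_xw(\omega_x),\qquad\frac{J^N}{N!}=\prod_{(x,y)}\frac{J_{xy}^{N_{xy}}}{N_{xy}!}.
\end{equation}
To justify it, expand in each sector of fixed particle number, which is finite-dimensional, and note that all terms are nonnegative.

Let $\alpha_x$ and $\beta_x$ be the multiplicities of $x$ in $Y$ and in $X$. By cyclicity of the trace,
\begin{equation}\label{eq:sources}
\frac{k!}{T^k}\Gamma^{(k)}_{\lambda,T}(X;Y)=\frac{Z^{X,Y}}Z,
\end{equation}
where $Z^{X,Y}$ is the series~\eqref{eq:dyson} with $\alpha_x$ boundary letters $b^*$ and $\beta_x$ boundary letters $b$ added to each $\omega_x$.

The classical model has the same expansion. If $m$ is the moment sequence of a measure $\sigma$, define $m(\omega)=m(\ell)$ for neutral words of length $\ell$, and $m(\omega)=0$ otherwise. Then
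\begin{equation}\label{eq:classical site}
m(\omega)=\int\bar u^{\#b^*}u^{\#b}\,d\sigma(r)\,d\theta .
\end{equation}
Replacing $w$ by $m$ at a site thus turns it into a classical spin with law $\sigma$. On an edge joining two such sites, the sum over the current gives back $e^{V_e(u)}$, whatever the law of the times.

\subsection{The weight of a word}
We must compare $w$ with $m_g$ for words of every length. For a function $f$ on words, consider its $L^2$ norm when the number of letters of each kind is fixed and the interior letters have independent uniform times. Let $\|f\|_\ell$ be the maximum of these norms over words of length $\ell$ with at most $2k$ boundary letters.

For a neutral word, let $y_0,\dots,y_\ell$ be the path which goes up by one at each $b^*$ and down by one at each $b$, normalized by $\min_j y_j=0$. We call $H(\omega)=\max_jy_j$ the \emph{height} of the word.

\begin{lemma}[\textbf{Quantum and classical weights}]\label{lem:words}\mbox{}
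\begin{itemize}
\item[(i)] For fixed $\ell$, $w(\omega)\to m_g(\omega)$ as $\nu\to0$, uniformly over words of length $\ell$.
\item[(ii)] For every $A>1$ there is $C$ such that $\|w\|_\ell\le CA^\ell m_g(\ell)$ for all $\ell$ and all $\nu\le1$.
\item[(iii)] Let $g_1>g$ and $H_0>0$. If $\nu$ is small enough, then $w(\omega)\ge m_{g_1}(\ell)$ for every $\ell$ and every neutral word of length $\ell$ with $H(\omega)\le H_0\sqrt\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
Set $\tau_0=0$, $\tau_{\ell+1}=1$ and $s_j=\nu(n+y_j)$. In the occupation number basis, a neutral word has the weight
\begin{equation}\label{eq:w}
w(\omega)=\frac\nu{z_\nu}\sum_{n\ge0}\ \prod_{j=1}^\ell\max(s_{j-1},s_j)^{1/2}\ \prod_{j=0}^\ell e^{-(\tau_{j+1}-\tau_j)W(s_j)},
\end{equation}
where $z_\nu=\nu\sum_ne^{-W(\nu n)}$ is bounded above and away from zero. Statement (i) is the convergence of these Riemann sums.

\smallskip
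\noindent\emph{Proof of} (ii). For bounded $\ell$ the weight is bounded, so we assume that there are $\ell'\ge\ell-2k\ge1$ interior letters. Condition on their order. The lengths $t_j$ of the $\ell'$ time intervals which follow them then have density $\ell'!$ on the simplex $\{\sum t_j\le1\}$. Fix $g'<g$. Since $W(s)\ge g's^2/2+s-C$, the square of the $n$-th term of the sum in~\eqref{eq:w} is at most
$$Ce^{-2\nu n}(\nu n+\ell)^{2k}\prod_{j\text{ interior}}(s_j+1)e^{-g't_js_j^2}.$$
Bound the indicator of the simplex by $\exp\big(\frac{\ell'}2(1-\sum t_j)\big)$ and integrate over all $t_j\ge0$. The expectation of the last product is at most
$$\ell'!\,e^{\ell'/2}\prod_{j\text{ interior}}\frac{s_j+1}{\ell'/2+g's_j^2}\le\ell'!\,e^{\ell'/2}\Big(\frac1{\sqrt{2g'\ell'}}+\frac2{\ell'}\Big)^{\ell'}=\Big(\frac\ell{2eg'}\Big)^{\ell/2}e^{o(\ell)}.$$
Summing over $n$ with Minkowski's inequality, we find $\|w\|_\ell\le\big(\ell/(2eg')\big)^{\ell/4}e^{o(\ell)}$. We conclude by Lemma~\ref{lem:site}(i), taking $g'$ close to $g$.

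\smallskip
\noindent\emph{Proof of} (iii). The empty word has weight one, so let $\ell\ge2$. Fix $g<g'<g_1$. For $s\in[\nu n,\nu n+\nu)$ we have $\max(s_{j-1},s_j)\ge s$ and $|s_j-s|\le\nu H_0\sqrt\ell$. The latter bound gives $W(s_j)\le vs+g's^2/2+C\nu\ell$. Comparing~\eqref{eq:w} with an integral over $s=r^2$, we obtain
$$w(\omega)\ge c\,e^{-C\nu\ell}m_{g'}(\ell).$$
By Lemma~\ref{lem:site}(i), the right side exceeds $m_{g_1}(\ell)$ for all $\ell\ge\ell_0$ and all small $\nu$, with $\ell_0$ independent of $\nu$. For $\ell<\ell_0$ we use (i) and $m_g(\ell)>m_{g_1}(\ell)$.
\end{proof}

For the rest of the proof of Theorem~\ref{thm:main} we fix
$$g_-=(1-\eps)g,\qquad A=(g/g_-)^{1/8},\qquad\zeta_\ell=1+(\ell/2g_-)^{1/4},$$
and we let $m^R$ be the moment sequence of $\sigma_g^R$. We will need the sum
\begin{equation}\label{eq:sum}
C_*:=\sup_{|v|\le1}\sum_{\ell\ge0}(\ell+1)^{2D}\,\frac{A^\ell m_g(\ell)\,e^{D\zeta_\ell^2}}{\zeta_\ell^\ell\,\sigma_{g_-}([\zeta_\ell,\infty))}.
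\end{equation}
It is finite, because its terms are $A^{-\ell}e^{o(\ell)}$ by Lemma~\ref{lem:site}(i).

\begin{corollary}[\textbf{Approximation by a bounded spin}]\label{cor:approx}\mbox{}\\
There is $c>0$ such that the following holds for all large $R$. If $\nu$ and $g_1-g\ge0$ are small enough, depending on $R$, then
$$\|w-m^R\|_\ell+|m_{g_1}(\ell)-m^R(\ell)|\le e^{-cR^4}A^\ell m_g(\ell)\qquad\text{for all }\ell\ge0 .$$
\end{corollary}

\begin{proof}
Choose $g'<g$ so close to $g$ that $m_{g'}(\ell)\le CA^\ell m_g(\ell)$. We have
$$\int_{r>R}r^\ell d\sigma_g\le Ce^{-(g-g')R^4/2}m_{g'}(\ell).$$
Using this also with $\ell=0$ for the normalization, we get
$$|m_g(\ell)-m^R(\ell)|\le Ce^{-(g-g')R^4/2}A^\ell m_g(\ell).$$
Next, consider the ratio of $\|w-m_g\|_\ell+|m_{g_1}(\ell)-m_g(\ell)|$ to $A^\ell m_g(\ell)$. For each $\ell$ it tends to zero as $\nu\to0$ and $g_1\to g$. It is also at most $CA^{-\ell/2}$, by Lemma~\ref{lem:words}(ii) applied with $\sqrt A$. Hence it tends to zero uniformly in $\ell$.
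\end{proof}

\subsection{Polymers}\label{sec:polymers}
We consider a slight generalization $\widetilde Z$ of the series~\eqref{eq:dyson}, depending on two parameters $0<p\le1$ and $\eta>0$.
\begin{itemize}
\item The weight at $x$ is $m^R+f_x$. The function $f_x$ is real, vanishes on non-neutral words, and satisfies $\|f_x\|_\ell\le\eta A^\ell m_g(\ell)$.
\item Given $N$, the times on different edges are independent. The joint law of the times on one edge has a density at most $1/p$ with respect to the uniform law.
\item The weights and the laws are invariant under reversal, which also exchanges $N_{xy}$ and $N_{yx}$.
\end{itemize}
Each edge belongs to two sites, so Finner's generalization of the Cauchy--Schwarz inequality~\cite{Finner} bounds the uniform average of $\prod_{x\in S}|f_x|$ by the product of the $L^2$ norms. For $S\subset\Lambda$ this gives
\begin{equation}\label{eq:finner}
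c_S(N):=\E\prod_{x\in S}f_x(\omega_x),\qquad|c_S(N)|\le\prod_{x\in S}p^{-D}\eta A^{\ell_x}m_g(\ell_x).
\end{equation}
Since $1/N!\le\prod_x\big((2D)^{\ell_x}/\ell_x!\big)^{1/2}$ and $m_g(\ell)\le C^\ell\ell^{\ell/4}$, all the series over currents below converge absolutely.

Let $E(S)$ be the set of edges meeting $S$, let $\partial S$ be the set of their endpoints outside $S$, and let $\bar S=S\cup\partial S$. A \emph{polymer} is a nonempty set which is connected by steps of length at most two. Every $U\subset\Lambda$ splits uniquely into polymers at mutual distances at least three. We write $S\sqsubset U$ for these, and note that their closures $\bar S$ are disjoint. Define
\begin{align}
Q_S(u)&=\sum_{N\text{ on }E(S)}\frac{J^N}{N!}\,c_S(N)\prod_{y\in\partial S}r_y^{\ell_y}\prod_{xy\in E(S)}e^{i(N_{yx}-N_{xy})(\theta_x-\theta_y)},\label{eq:Q}\\
K(S,u)&=Q_S(u)\prod_{e\in E(S)}e^{-V_e(u)},\nonumber
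\end{align}
where $\ell_y$ counts only the jumps on $E(S)$. Reversal invariance makes $Q_S$ real. By neutrality, $Q_S$ depends only on the spins in $\partial S$. Expanding $\prod_x(m^R+f_x)$ and using~\eqref{eq:classical site}, we obtain
\begin{equation}\label{eq:polymer}
\widetilde Z=\int\prod_ee^{V_e(u)}\sum_{U\subset\Lambda}\prod_{S\sqsubset U}K(S,u)\prod_xd\sigma_g^R(r_x)\,d\theta_x .
\end{equation}

To bound $K$, fix $N$ and radii $r\le R$. Put $\rho_x=\zeta_{\ell_x}$ on $S$ and $\rho_y=r_y$ on $\partial S$. Then
\begin{equation}\label{eq:rho}
\frac{J^N}{N!}\prod_{x\in\bar S}\rho_x^{\ell_x}\le\prod_{xy\in E(S)}e^{2J_{xy}\rho_x\rho_y}\le\prod_{x\in S}e^{D\zeta_{\ell_x}^2+DR^2}.
\end{equation}
At most $\prod_{x\in S}(\ell_x+1)^{2D}$ currents on $E(S)$ have given lengths $(\ell_x)_{x\in S}$. From~\eqref{eq:sum}, \eqref{eq:finner} and $|V_e|\le2R^2$ we deduce
\begin{equation}\label{eq:K}
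|K(S,u)|\le\big(C_*p^{-D}\eta\,e^{3DR^2}\big)^{|S|}.
\end{equation}
We will combine this with the following standard fact, whose inductive proof goes back to Dobrushin~\cite{Dobrushin}.

\begin{lemma}[\textbf{Polymer partition functions}]\label{lem:polymer}\mbox{}\\
There is $\delta=\delta(D)>0$ with the following property. Let $K(S)$ be real numbers with $|K(S)|\le\delta^{|S|}$, and let $\Xi(\Lambda')=\sum_{U\subset\Lambda'}\prod_{S\sqsubset U}K(S)$. Then, for all $\Lambda'\subset\Lambda$ and $x\in\Lambda'$,
$$\Xi(\Lambda')>0,\qquad\frac12\le\frac{\Xi(\Lambda')}{\Xi(\Lambda'\setminus\{x\})}\le\frac32 .$$
\end{lemma}

\begin{proof}
We have
$$\Xi(\Lambda')-\Xi(\Lambda'\setminus\{x\})=\sum_{S:\,x\in S\subset\Lambda'}K(S)\,\Xi(\{y\in\Lambda':\dist(y,S)\ge3\}).$$
By induction on $|\Lambda'|$, the last factor lies between $0$ and $2^{(D^2+1)|S|}\,\Xi(\Lambda'\setminus\{x\})$. At most $(eD^2)^n$ polymers of size $n$ contain $x$. For small $\delta$ the sum is therefore at most $\Xi(\Lambda'\setminus\{x\})/2$ in absolute value.
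\end{proof}

\section{Proof of the main theorem}

Throughout this section $O(u)=\operatorname{Re}(\bar u^\alpha u^\beta)$, so that $\gamma_g^{(k)}(X;Y)=\av O_{\sigma_g}$.

\subsection{Lower bound}
Let $g_2=(1+\eps/2)g$. For $B\subset\Lambda$, let $G(B)$ be the expectation of $O$ in the classical model with one-site measures $\delta_0$ on $B$ and $\sigma_{g_2}$ elsewhere. By Lemma~\ref{lem:GW}, $G$ is nonnegative and nonincreasing in $B$. We write $\E_t$ for the expectation when the sites belong to $B$ independently with probability $t$.

We use the usual criterion for stochastic domination. If each element belongs to a random set with conditional probability at least (at most) $t$, given the rest of the set, then the set dominates (is dominated by) a Bernoulli set of parameter $t$.

\medskip
\noindent\textbf{Step 1. Dilution of the classical model.} We claim that there is $q_0>0$ such that
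\begin{equation}\label{eq:dilution}
\E_{q_0}G(B)\ge\gamma^{(k)}_{(1+\eps)g}(X;Y).
\end{equation}
We argue as in~\cite{DG}. By Lemmas~\ref{lem:site}(iii) and~\ref{lem:GW}, the right side is at most $\av O_{(1-q)\sigma_{g_2}+q\delta_0}$ for some $q>0$. This is the average of $G(B)$ for the law proportional to $q^{|B|}(1-q)^{|\Lambda\setminus B|}z(B)$, where $z(B)$ is the partition function of the model defining $G(B)$. For $x\notin B$, Jensen's inequality and~\eqref{eq:apriori}, applied on $\Lambda\setminus B$, give
$$\frac{z(B\cup\{x\})}{z(B)}=\Big\langle\exp\Big(-\sum_{e\ni x}V_e\Big)\Big\rangle\ge e^{-C}.$$
The conditional probability that $x\in B$ is thus at least $q_0:=qe^{-C}$. Since $G$ is nonincreasing, \eqref{eq:dilution} follows.

\medskip
\noindent\textbf{Step 2. Decomposition of the quantum model.} Fix $0<p<1/9$ with $9p+D\sqrt{9p}\le q_0$. We will choose $R$ large, then $g_1\in(g,g_2)$ close to $g$, and finally $\nu$ small.

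Call the times on an edge \emph{regular} if, for each of its two orientations, the $n$ corresponding times satisfy
$$\sup_{0\le\tau\le1}\big|\#\{i:\tau_i\le\tau\}-n\tau\big|\le H_1\sqrt n .$$
By the Dvoretzky--Kiefer--Wolfowitz inequality~\cite{DKW}, this fails with probability at most $Ce^{-2H_1^2}$, whatever the numbers of jumps. We fix $H_1$ so that this is at most $p$. The uniform law of the times on an edge can then be written $(1-p)P^0+pP^1$, where $P^0$ is the law conditioned on regularity and $P^1$ is another probability measure. Both have densities at most $1/p$, and both families are invariant under reversal. We attach to each edge a label $\xi_e\in\{0,1\}$ which records the law that is used.

Suppose that all the edges at $x$ have label $0$, and that $\omega_x$ is neutral with at most $2k$ boundary letters. The numbers of interior letters $b$ and $b^*$ then differ by at most $2k$. By regularity,
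$$H(\omega_x)\le8k+2H_1\sqrt{2D\ell_x}.$$
Lemma~\ref{lem:words}(iii) now gives $w(\omega_x)\ge m_{g_1}(\omega_x)$ for small $\nu$. At such a site we write
$$w=(1-p)\,m_{g_1}+p\,w^1,\qquad w^1:=m_{g_1}+\frac{w-m_{g_1}}p,$$
and $w^1$ is nonnegative on all the words which occur. A label $\xi_x=0$ selects $m_{g_1}$, and $\xi_x=1$ selects $w^1$. At a site which meets an edge with label $1$ we keep the weight $w$, for both values of $\xi_x$.

In this way $Z$ and $Z^{X,Y}$ are the averages of series $Z_\xi$ and $Z_\xi^{X,Y}$ over independent Bernoulli labels of parameter $p$. All the terms of these series are nonnegative.

\medskip
\noindent\textbf{Step 3. Erasing the defects.} Let $B(\xi)$ consist of the sites with label $1$ and the endpoints of the edges with label $1$. We claim that
\begin{equation}\label{eq:erase}
Z_\xi^{X,Y}\ge G(B(\xi))\,Z_\xi .
\end{equation}
If $B(\xi)$ contains a point of $X$ or $Y$, the right side vanishes. Otherwise, use~\eqref{eq:classical site} outside $B(\xi)$ and sum over the currents on the edges meeting $B(\xi)$. This produces a power series $F$ in the outside spins, which is the same for $Z_\xi$ and $Z_\xi^{X,Y}$. Its coefficients are nonnegative, and $F(\bar u)=F(u)$ by reversal invariance. Hence $F$ is a nonnegative combination of real parts of monomials. With $\av\cdot$ the classical expectation on $\Lambda\setminus B(\xi)$ for the coupling $g_1<g_2$, Lemmas~\ref{lem:GW} and~\ref{lem:site}(ii) give
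$$\frac{Z_\xi^{X,Y}}{Z_\xi}=\frac{\av{OF}}{\av F}\ge\av O\ge G(B(\xi)).$$

\medskip
\noindent\textbf{Step 4. The defects are rare.} By Corollary~\ref{cor:approx}, each $Z_\xi$ has the form studied in Section~\ref{sec:polymers}, with $\eta=e^{-cR^4}/p$. We choose $R$ so large that~\eqref{eq:K} gives $|K(S,u)|\le\delta^{|S|}$. Changing one label affects only the polymers which contain one of two given sites. By Lemma~\ref{lem:polymer} and~\eqref{eq:polymer}, all the $Z_\xi$ are positive, and such a change multiplies $Z_\xi$ by at most $9$.

Let $\widetilde\E$ be the expectation for the Bernoulli law of the labels, reweighted by $Z_\xi/Z$. Under this law, each label equals $1$ with conditional probability at most $9p$. The labels are thus dominated by independent ones of parameter $9p$. Write each of the latter edge labels as a product of two independent Bernoulli variables of parameter $\sqrt{9p}$, one for each endpoint. This shows that $B(\xi)$ is dominated by a Bernoulli set of sites of parameter $9p+D\sqrt{9p}\le q_0$. By~\eqref{eq:erase} and~\eqref{eq:dilution},
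$$\frac{Z^{X,Y}}Z\ge\widetilde\E\,G(B(\xi))\ge\E_{q_0}G(B)\ge\gamma^{(k)}_{(1+\eps)g}(X;Y).$$
In view of~\eqref{eq:sources}, this is the lower bound in~\eqref{eq:main}.\qed

\subsection{Upper bound}\label{sec:upper}
We first move the observable to classical sites. Attach to each $x\in\Lambda$ two new vertices $x^\pm$, by edges with $J=1$. They carry classical spins of fixed modulus $s\in(0,1]$ and uniform phase. We do this both in the classical model with coupling $g_-$ and in the series~\eqref{eq:dyson}. In the latter, a jump on a new edge places a \emph{boundary} letter at $x$. On words with more than $2k$ boundary letters we redefine $w=m_g$. Reversal invariance is preserved. Moreover, Corollary~\ref{cor:approx} with $g_1=g$ now bounds $w-m^R$ for any number of boundary letters.

Consider the observable
$$O^*(u)=\cos\Big(\sum_x\alpha_x\theta_{x^+}-\sum_x\beta_x\theta_{x^-}\Big).$$
Let $Z_{\rm q}(O^*)$ and $Z_{\rm cl}(O^*)$ be its unnormalized expectations in the two extended models. Integrating over the new phases forces at least $2k$ jumps on the new edges. The terms with exactly $2k$ such jumps reproduce the boundary letters of~\eqref{eq:sources}, or their reversal. Thus, for fixed $\Lambda$ and $\nu$,
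$$\lim_{s\to0}\frac{\alpha!\,\beta!}{s^{2k}}\frac{Z_{\rm q}(O^*)}{Z_{\rm q}(1)}=\frac{Z^{X,Y}}Z,\qquad\lim_{s\to0}\frac{\alpha!\,\beta!}{s^{2k}}\frac{Z_{\rm cl}(O^*)}{Z_{\rm cl}(1)}=\gamma^{(k)}_{g_-}(X;Y).$$
It is enough to prove, for $\nu$ small independently of $s$, that
$$\mathcal D:=Z_{\rm cl}(O^*)Z_{\rm q}(1)-Z_{\rm cl}(1)Z_{\rm q}(O^*)\ge0 .$$

We apply Section~\ref{sec:polymers} with $f_x=w-m^R$, $p=1$ and $\eta=e^{-cR^4}$. Polymers are still subsets of $\Lambda$, but $E(S)$ and $\partial S$ refer to the extended graph. Put $\pi_x=\sigma_{g_-}\otimes\sigma_g^R$ for $x\in\Lambda$, and $\pi_{x^\pm}=\delta_s\otimes\delta_s$. By~\eqref{eq:polymer},
\begin{equation}\label{eq:D}
\mathcal D=\int\big(O^*(u)-O^*(u')\big)\prod_ee^{V_e(u)+V_e(u')}\sum_{U\subset\Lambda}\prod_{S\sqsubset U}K(S,u')\prod_xd\pi_x\,d\phi\,d\psi .
\end{equation}
The term $U=\emptyset$ is Ginibre's integral. The next proposition bounds the contribution of a polymer by the part of this integral which it replaces.

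\begin{proposition}[\textbf{Relative bound on a polymer}]\label{pro:key}\mbox{}\\
Let $\delta$ be as in Lemma~\ref{lem:polymer}. One can fix $R$ so that the following holds for all small $\nu$. For every polymer $S$ and every monomial $\Theta=\prod_{y\in\partial S}(r_y+r_y')^{i_y}(r_y-r_y')^{j_y}$,
$$\int\Theta\,\big(K(S,u')+\delta^{|S|}\big)\prod_{e\in E(S)}e^{V_e(u)+V_e(u')}\prod_{x\in\bar S}d\pi_x\ \succeq\ 0$$
as a kernel in $(\phi,\psi)$.
\end{proposition}

\begin{proof}
In this proof, products over edges run over $E(S)$ and $d\pi=\prod_{x\in\bar S}d\pi_x$. We must show that $\mathsf K\succeq-\delta^{|S|}\mathsf M$, where
$$\mathsf K=\int\Theta\,Q_S(u')\prod_ee^{V_e(u)}d\pi,\qquad\mathsf M=\int\Theta\prod_ee^{V_e(u)+V_e(u')}d\pi .$$
Exchanging $\phi$ and $\psi$ conjugates $u$ and fixes $u'$. Since $Q_S$ is real, $\mathsf K$ is self-adjoint. It therefore suffices to prove $\mathsf K\dom\delta^{|S|}\mathsf M$.

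We use auxiliary measures $\widetilde\pi_x$, all supported on $\{r\ge r'\}$. For $y\in\partial S$, let $\widetilde\pi_y$ be the image of $\pi_y$ under $(r,r')\mapsto(\max(r,r'),\min(r,r'))$. For $x\in S$, let $\widetilde\pi_x$ be the product of $\mathbf 1_{r\ge1}\sigma_{g_-}$ with $\sigma_g^R$ conditioned on $[0,1/(40R)]$.

\medskip
\noindent\textbf{Step 1. Removing the second field.} Fix a current $N$ on $E(S)$ and radii $r,r'$ with $r'\le R$. Put $\rho_x=\zeta_{\ell_x}$ on $S$ and $\rho_y=r'_y$ on $\partial S$. Define new radii $\widetilde r\ge\max(r,\rho)$ as follows. On $\partial S$, let $\widetilde r_y=\max(r_y,r_y')$. On $S$, let $\widetilde r_x=r_x$ if $r_x\ge\rho_x$. Otherwise, let $\widetilde r_x$ be an independent sample of $\sigma_{g_-}$ conditioned on $[\rho_x,\infty)$. Let $\widetilde u$ have the moduli $\widetilde r$ and the phases of $u$.

On each edge $xy$ we apply Lemma~\ref{lem:edge}(i) to the angles $\phi_x-\phi_y$ and $\psi_x-\psi_y$, with
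$$t=J_{xy}r_xr_y,\qquad t_0=J_{xy}\rho_x\rho_y,\qquad t_1=J_{xy}\widetilde r_x\widetilde r_y .$$
Multiply these relations, and use~\eqref{eq:finner} and the second inequality of~\eqref{eq:rho}. The term $Q_{S,N}$ of index $N$ in~\eqref{eq:Q} then satisfies
$$\Theta\,Q_{S,N}(u')\prod_ee^{V_e(u)}\ \dom\ |\Theta|\prod_{x\in S}\Big(\eta\,e^{DR^2}\,\frac{A^{\ell_x}m_g(\ell_x)e^{D\zeta_{\ell_x}^2}}{\zeta_{\ell_x}^{\ell_x}}\Big)\prod_ee^{V_e(\widetilde u)} .$$
We now integrate over the radii. For $x\in S$, the law of $\widetilde r_x$ is $\sigma_{g_-}$ conditioned on $[\zeta_{\ell_x},\infty)$. It is bounded by $\mathbf 1_{r\ge1}\sigma_{g_-}/\sigma_{g_-}([\zeta_{\ell_x},\infty))$. On $\partial S$, the factor $|\Theta|$ is the value of $\Theta$ at the ordered pairs of radii. Summing over $N$ with~\eqref{eq:sum}, we obtain
\begin{equation}\label{eq:step1}
\mathsf K\ \dom\ \big(C_*\eta\,e^{DR^2}\big)^{|S|}\int\Theta\prod_ee^{V_e(u)}d\widetilde\pi .
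\end{equation}

\medskip
\noindent\textbf{Step 2. Restoring the second field.} Consider an edge $xy$ with $x\in S$. On the support of $\widetilde\pi$ we have $r'_x\le1/(40R)\le r_x/40$ and $r'_y\le\min(r_y,R)$. Hence
$$J_{xy}r'_xr'_y\le\min(J_{xy}r_xr_y,1)/40 .$$
Also $\Theta\ge0$ on this support. Lemma~\ref{lem:edge}(ii) and Schur's theorem give
\begin{equation}\label{eq:step2}
\int\Theta\prod_ee^{V_e(u)}d\widetilde\pi\ \preceq\ 2^{D|S|}\int\Theta\prod_ee^{V_e(u)+V_e(u')}d\widetilde\pi .
\end{equation}

\medskip
\noindent\textbf{Step 3. Restoring the measures.} For $y\in\partial S$ we have $[\widetilde\pi_y]_{ij}=[\pi_y]^+_{ij}$. For $x\in S$ we have $\widetilde\pi_x\le CR^2\pi_x$, because $\sigma_g^R([0,1/(40R)])\ge cR^{-2}$. At the new vertices $\widetilde\pi=\pi$. By Lemma~\ref{lem:site}(ii), in all cases
$$0\le[\widetilde\pi_x]_{ij}\le CR^2[\pi_x]_{ij},$$
with $C$ independent of $R$. The integrand on the right of~\eqref{eq:step2} belongs to $\cC$. Integrating its expansion term by term, we find
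\begin{equation}\label{eq:step3}
\int\Theta\prod_ee^{V_e(u)+V_e(u')}d\widetilde\pi\ \preceq\ (CR^2)^{(D+1)|S|}\,\mathsf M .
\end{equation}
Together, \eqref{eq:step1}, \eqref{eq:step2} and~\eqref{eq:step3} yield
$$\mathsf K\dom\big(CR^{2D+2}e^{DR^2-cR^4}\big)^{|S|}\,\mathsf M .$$
The quantity in parentheses is less than $\delta$ for large $R$.
\end{proof}

We can now finish the proof. In~\eqref{eq:D}, write $K=(K+\delta^{|S|})-\delta^{|S|}$ and expand. This gives
$$\sum_{U}\prod_{S\sqsubset U}K(S,u')=\sum_U\Xi_-\big(\{x\in\Lambda:\dist(x,U)\ge3\}\big)\prod_{S\sqsubset U}\big(K(S,u')+\delta^{|S|}\big),$$
where $\Xi_-$ is the polymer partition function with activities $-\delta^{|S|}$. It does not depend on the fields, and it is positive by Lemma~\ref{lem:polymer}.

Fix $U$. By~\eqref{eq:cone}, the function
$$\big(O^*(u)-O^*(u')\big)\prod_{e\notin E(U)}e^{V_e(u)+V_e(u')}$$
belongs to $\cC$, and it does not involve the sites of $U$. Expand it, and integrate each term of~\eqref{eq:D} over the radii. A site outside $\bar U$ contributes a moment $[\pi_x]_{ij}\ge0$. The sets $\bar S$ with $S\sqsubset U$ are disjoint, and each contributes a positive kernel by Proposition~\ref{pro:key}. We are left with a product of positive kernels, whose integral over $(\phi,\psi)$ is nonnegative. Hence $\mathcal D\ge0$, and Theorem~\ref{thm:main} is proved.\qed

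\subsection{Convergence of the critical temperatures}

\begin{proof}[Proof of Corollary~\ref{cor:Tc}]
We first check that the classical thresholds are finite and positive.

\medskip
\noindent\textbf{Step 1. Large $g$.} By Lemma~\ref{lem:GW}, $\av{|u_x|^2u_x\bar u_0}\ge m_g(2)\av{u_x\bar u_0}$. Inserting this in~\eqref{eq:ibp} gives
$$\big(-\Delta-\kappa+g\,m_g(2)\big)\gamma_g^{(1)}(\cdot\,;0)\le\delta_0 .$$
For large $g$ we have $g\,m_g(2)\ge c\sqrt g>\kappa$. The maximum principle then gives exponential decay, uniformly in $L$. Thus $g_{\rm BEC}$ and $g_\infty$ are finite.

\medskip
\noindent\textbf{Step 2. Small $g$.} Fix a cube $Q$ such that the restriction $h_Q$ of $h$ has a negative eigenvalue. Any minimizer $u$ of $\av{u,h_Qu}+\frac12\sum_Q|u_x|^4$ is then nonzero. It vanishes nowhere, by the Euler--Lagrange equation for the minimizer $|u|$. By Laplace's method, under the Gibbs measure on $Q$,
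\begin{equation}\label{eq:cube}
\min_{x\in Q}|u_x|\ge cg^{-1/2}\quad\text{with probability tending to one as }g\to0 .
\end{equation}
Lemma~\ref{lem:GW} gives $\gamma_g^{(1)}(0;0)\ge c/g$ on large tori. The infrared bound~\cite{FSS} states that the Fourier transform of $\gamma^{(1)}_g$ at nonzero momenta is at most that of $(-\Delta)^{-1}$. For $d\ge3$ it yields $\varrho[\gamma_g^{(1)}]\ge c/g-C_d>0$. Subsequential limits of $\gamma_g^{(1)}$ as $L\to\infty$ then have a Fourier transform with an atom at zero, so that also $\gm[\gamma_g^{(1)}]=0$.

For $d=2$, we bound $\gamma_g^{(1)}$ from below by restricting to a large square tiled by translates of $Q$. Given the moduli $r$, the phases form an XY model with couplings $2r_xr_y$. Let $z(r)$ be its partition function, and let $z_0(r)$ be the same with the edges between different cubes removed. By Ginibre's inequality, the conditional two-point function and the ratio $z/z_0$ are nondecreasing in $r$, and $\partial_{r_x}\partial_{r_y}\log z_0\ge0$. The FKG inequality~\cite{FKG} shows that the law of $r$ dominates the product of the laws on the separate cubes.

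Given $t<1$, take $g$ so small that~\eqref{eq:cube} fails with probability at most $(1-t)^{|Q|}$. The product law then dominates $cg^{-1/2}$ times a Bernoulli field of parameter $t$. By~\cite[Theorem~1.1]{DG}, for $t$ close to one and large coupling, the averaged two-point function of the site-diluted planar XY model decays only polynomially. Hence $\gm[\gamma_g^{(1)}]=0$ for small $g$.

\medskip
\noindent\textbf{Step 3. Conclusion.} Theorem~\ref{thm:main} is uniform in $L$. For $\lambda\le\lambda_0$ and all $g=\lambda T\ge g_0$ it therefore gives
\begin{gather*}
\varrho\big[\gamma^{(1)}_{(1+\eps)g}\big]\le T^{-1}\varrho\big[\Gamma^{(1)}_{\lambda,T}\big]\le\varrho\big[\gamma^{(1)}_{(1-\eps)g}\big],\\
\gm\big[\gamma^{(1)}_{(1-\eps)g}\big]\le\gm\big[\Gamma^{(1)}_{\lambda,T}\big]\le\gm\big[\gamma^{(1)}_{(1+\eps)g}\big].
\end{gather*}
The classical quantities are monotone in $g$. Taking $g_0<g_{\rm BEC}/2$, we obtain
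$$\frac{g_{\rm BEC}}{1+\eps}\le\lambda T_{\rm BEC}(\lambda)\le\frac{g_{\rm BEC}}{1-\eps},$$
with condensation whenever $g_0\le\lambda T<g_{\rm BEC}/(1+\eps)$. The same argument applies to $T_\infty$. Finally, the last two limits in the corollary hold at every continuity point of the monotone functions $g\mapsto\varrho[\gamma_g^{(1)}]$ and $g\mapsto\gm[\gamma_g^{(1)}]$.
\end{proof}

\end{document}
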